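\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ins}{ins}
\DeclareMathOperator{\del}{del}

\begin{document}
\title{Global Fluctuations of the Discrete Coulomb Gas\\ at Every Temperature}
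\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the global fluctuations of $N$ particles on the integers with interaction $\prod|x_i-x_j|^\beta$, for every $\beta>0$ and for a general class of weights containing the Meixner weight. When the equilibrium measure has one band, linear statistics are asymptotically Gaussian, with the variance found by Johansson for the continuous gas [Duke Math. J. {\bf 91} (1998), 151--204]. When it has several bands, an independent discrete Gaussian appears. For this gas such results were known only at $\beta=2$. The proof inserts and deletes short pieces of the configuration at points where the equilibrium density is rational. We also show that the lattice cannot always be ignored: for the symmetric Krawtchouk weight at half filling, the Gaussian law fails when $\beta$ is large.
\end{abstract}

\noindent{\bf AMS Subject Classification:} Primary 60F05; Secondary 33C45, 41A60, 82B20.

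\noindent{\bf Keywords:} Global fluctuations; discrete Coulomb gas; Meixner weight; Farey fractions; discrete Gaussian distribution.

\section{Introduction}

The subject of this paper is the large-$N$ behavior of the discrete Coulomb gas. Given $\beta>0$ and a weight $w$ on a set $\Omega$ of consecutive integers, this is the random set $X=\{x_1,\dots,x_N\}\subset\Omega$ with distribution
\begin{equation}\label{gas}
\PP(X)=\frac1{Z_N}\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^Nw(x_i)^{\beta/2}.
\end{equation}
Johansson \cite{Jo00} studied it in his work on shape fluctuations in a random growth model. That model corresponds to $\beta=2$ and the Meixner weight
\begin{equation}\label{meixner}
w(x)=\frac{(\gamma)_x\,c^x}{x!},\qquad x=0,1,2,\dots,\qquad\gamma>0,\quad0<c<1.
\end{equation}

When $\beta=2$, the average of the random polynomial $\prod(z-x_i)$ is the monic orthogonal polynomial of degree $N$. Its asymptotic behavior was found by Baik, Kriecherbauer, McLaughlin and Miller \cite{BKMM} for a general class of weights, and Wang and Wong \cite{WW} gave two formulas for the Meixner weight which together cover the whole plane. The corresponding global question about the gas concerns the random polynomial itself or, more generally, the linear statistics
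\[
\cN(f):=\sum_{i=1}^Nf(x_i/N).
\]

The law of large numbers for $\cN(f)$ is known for all $\beta$; see \cite{Jo00,Fe}. For particles on the real line the fluctuations are known as well. If the equilibrium measure has a single band $[a,b]$, Johansson \cite{Jo98} proved that they are Gaussian with variance
\begin{equation}\label{var}
\frac1{2\beta}\sum_{k\ge1}k\hat f_k^{\,2},\qquad
\hat f_k:=\frac2\pi\int_0^\pi f\Big(\frac{a+b}2+\frac{b-a}2\cos\vartheta\Big)\cos k\vartheta\,d\vartheta .
\end{equation}
Shcherbina \cite{Sh} and Borot and Guionnet \cite{BG} showed that several bands produce an additional discrete Gaussian. These proofs rest on loop equations, which come from integration by parts.

On the lattice, the case $\beta=2$ was treated by Breuer and Duits \cite{BD}, by Borodin, Gorin and Guionnet \cite{BGG} and, for several bands with fluctuating occupation numbers, by Borot, Gorin and Guionnet \cite{BGG2}. The last two works allow general $\beta$, but for a different measure. To obtain discrete loop equations, they replace $|x_i-x_j|^\beta$ by a ratio of gamma functions and place each particle on its own shifted lattice. The result agrees with (\ref{gas}) only at $\beta=2$. Das and Dimitrov \cite[\S1.1]{DD} point out that the global fluctuations of (\ref{gas}) have not been established for any other $\beta$, and we know of no later result.

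We shall solve this problem for every $\beta>0$ and any finite number of bands. The main hypothesis is that the equilibrium density has only finitely many critical points in the bands, each of finite order. In particular, (\ref{var}) holds for the Meixner weight at all temperatures.

The obstacle is that a fluctuation of order one in $\cN(f)$ corresponds to moving each particle by a bounded, and in general fractional, number of lattice spacings. Such a move is not available, and the lattice can indeed pin the gas. A transition of this kind at half filling has been discussed in the physics literature \cite{NS}, and we shall prove that (\ref{var}) is false for large $\beta$ in a classical example with constant density $1/2$. For the related discrete Gaussian chain, Garban \cite{Ga} obtained a Gaussian limit at high temperature.

Our main idea is to exploit the variation of the density $\rho$. Near a point where $\rho=p/q$, we insert into the configuration a piece with $q$ sites and $p$ particles. The piece is electrically neutral. It pushes the rest of the gas by $q$ sites, and so changes the counting function to its right by $p-q\rho$. Combinations of insertions and deletions change the counting function by the elements of a lattice of functions, and this lattice is fine enough to imitate a continuum. The local cost of an insertion cannot be computed, but we only need to know that it is not random.

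Three ingredients are borrowed. Moving one particle and applying a maximum principle is a known way to bound a Coulomb potential; see \cite{Th} and also \cite{CH}. Counting insertions against deletions goes back to Kesten's ratio limit theorem for self-avoiding walks \cite{Ke}. The piecewise linear functions attached to Farey fractions are the Schauder hats of \cite{Mu}.

The paper is organized as follows. In Section 2, we state the hypotheses, express (\ref{gas}) through a height function and bound that function. In Section 3, we introduce the lattice of auxiliary functions. In Section 4, we construct the insertions and deletions and compute their effect on the law of the gas. In Section 5, we state and prove the main results and compare them with those in the literature.

\section{Formulation in terms of the height function}

Let $\cI$ be a closed interval, possibly unbounded. We let $N$ run through values for which the finite endpoints of $N\cI$ are integers, and take $\Omega=\{x\in\Z:[x,x+1]\subset N\cI\}$. The weight may depend on $N$, and we write
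\[
-\tfrac12\log w(x)=NV(x/N)+U_N(x).
\]
The number $\beta>0$ is fixed and $N$ is large. The letters $C$ and $\delta$ denote large and small positive constants, independent of $N$, which may change from line to line. For a sequence $u$ we put $\na u(x)=u(x+1)-u(x)$. Our hypotheses are the following.

\begin{enumerate}[({A}1)]
\item $V$ is continuous on $\cI$ and $C^2$ in its interior. There are a continuous probability density $\rho$ on $\cI$ and a set $S=[a_0,b_0]\cup\dots\cup[a_d,b_d]$ in the interior of $\cI$, with $a_0<b_0<\dots<b_d$, such that $0<\rho<1$ in the interior of $S$ and $\rho\in\{0,1\}$ elsewhere. For some constant $l$, the function
\[
\zeta(s):=V(s)-\int\log|s-t|\,\rho(t)\,dt-l
\]
vanishes on $S$. Off $S$ it is positive where $\rho=0$ and negative where $\rho=1$, and $|\zeta(s)|\ge\delta\log(1+\dist(s,S)^A)$ for some $A\ge1$.
\item $\rho$ is $C^2$ in the interior of $S$. There are a finite set $E$ with $\partial S\subset E\subset S$ and exponents $\alpha_e>0$ such that, on $S\setminus E$,
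\[
\delta\le|\rho'(s)|\prod_{e\in E}|s-e|^{1-\alpha_e}\le C,\qquad|\rho''(s)|\le C\dist(s,\partial S)^{-A}.
\]
\item $|U_N(x)|\le C\log(N+|x|)$ on $\Omega$. For $x/N$ in a neighborhood of $[a_0,b_d]$, we have $\na U_N=O(N^{-1})$ and $\na^2U_N=O(N^{-2})$.
\end{enumerate}

Thus $\rho$ is the constrained equilibrium density. We set $\rho=0$ outside $\cI$. The intervals $[a_i,b_i]$ are the {\it bands}, and $(b_{i-1},a_i)$, $1\le i\le d$, are the {\it gaps}. Conditions (A1) and (A2) hold in the generic analytic situation of \cite{BKMM}, in which $\rho$ is analytic inside the bands with square-root behavior at their ends and the variational inequalities are strict.

For the Meixner weight, $\cI=[0,\infty)$ and $V(s)=-\frac s2\log c$, and (A3) is immediate. There is one band $[a,b]$, with $\rho=1$ on $[0,a]$, $\rho=0$ on $[b,\infty)$ and
\begin{equation}\label{ab}
a=\frac{1-\sqrt c}{1+\sqrt c},\qquad b=\frac1a,\qquad\rho'(s)=-\frac1{\pi s\sqrt{(s-a)(b-s)}}\quad(a<s<b).
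\end{equation}
In terms of the function $\phi$ of \cite[\S3]{WW}, we have $\zeta=\operatorname{Re}\phi_+$ and $\pi\rho=\operatorname{Im}\phi'_+$. Hence (A1) and (A2) hold with $A=3/2$.

Let $\eta_x$ be the indicator of $x\in X$. We define the charges and the {\it height function} by
\[
\rho_x:=\int_x^{x+1}\rho(t/N)\,dt,\qquad\xi_x:=\eta_x-\rho_x,\qquad h(x):=\sum_{y<x}\xi_y .
\]
The total charge is zero, so $h$ has finite support. Put $g(0)=1$ and $g(k)=-\log|k|$ for $k\ne0$, and let $J(k)=g(k+1)+g(k-1)-2g(k)$. For $k\ge1$ we have $\delta k^{-2}\le J(k)\le Ck^{-2}$ and $|\na J(k)|\le Ck^{-3}$. For finitely supported sequences, summation by parts gives
\[
B(u,v):=\sum_{x,y}g(x-y)\na u(x)\na v(y)=\sum_{x<y}J(y-x)(u(x)-u(y))(v(x)-v(y))=\sum_xu(x)\,\cJ v(x),
\]
where $\cJ v(x)=\sum_{y\ne x}J(x-y)(v(x)-v(y))$. If $v$ is supported in $[-CN,CN]$, then $\sum_x|v(x+k)-v(x)|\le\min(|k|,CN)\|\na v\|_1$. Therefore
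\begin{equation}\label{Bbound}
\|\cJ v\|_1\le C\log N\,\|\na v\|_1,\qquad|B(u,v)|\le C\log N\,\|u\|_\infty\|\na v\|_1 .
\end{equation}

We need to compare sums with integrals. Let $k_0(s)=g(\lfloor s\rfloor)+\log|s|$ and $\cK u(x)=\int k_0(t-x)u(t/N)\,dt$, so that
\begin{equation}\label{K}
\sum_yg(x-y)\int_y^{y+1}u(t/N)\,dt=-\int\log|x-t|\,u(t/N)\,dt+\cK u(x).
\end{equation}
For $|s|\ge4$ and $j=0,1,2$ we have $\na^jk_0(s)=O(|s|^{-1-j})$. Hence $\sum_{|x|\le CN}|k_0(t-x)|\le C\log N+C|\log\dist(t,\Z)|$. Call a compactly supported function $u$ {\it regular} if $u\in L^p$ and $\|u(\cdot+t)-u\|_{L^p}\le C|t|^\delta$ for some $p>1$. For such $u$, H\"older's inequality gives
\begin{equation}\label{Kbound}
\sum_{|x|\le CN}|\cK u(x)|\le CN\log N,\qquad\sum_{|x|\le CN}|\na\cK u(x)|\le N^{1-\delta}.
\end{equation}

\begin{lem}\label{lem-H}
The probability $\PP(X)$ is proportional to $e^{-\beta H(X)}$, where
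\[
H(X)=\tfrac12B(h,h)+\sum_xr_x\xi_x,\qquad r_x=N\zeta(x/N)+r^0_x .
\]
Here $|r^0_x|\le C\log(N+|x|)$, and on the integers of $[Na_0,Nb_d]$ we have
\[
\|\na r^0\|_1\le C\log N,\qquad\|\na r^0\|_\infty+\|\na^2r^0\|_1\le N^{-\delta}.
\]
\end{lem}

\begin{proof}
We have $-\sum_{i<j}\log|x_i-x_j|=\frac12\sum g(x-y)\eta_x\eta_y-N/2$. Substituting $\eta_x=\rho_x+\xi_x$ and using (\ref{K}) gives the formula with $r^0=U_N+\cK\rho$, and $|\cK\rho|\le C\log N$. By a smooth cutoff, write $\rho=u_1+u_2$, where $u_1$ is supported in the interior of $\cI$ and $u_2$ vanishes near $[a_0,b_d]$. On $[Na_0,Nb_d]$ we have $\na^j\cK u_2=O(N^{-j})$ for $j=1,2$. By (A2), the function $u_1'$ is regular; to see this, treat separately the points within a small power of $|t|$ from $\partial S$. Since $\na\cK u_1=N^{-1}\int_0^1\cK[u_1'(\cdot+s/N)]\,ds$, the two $\ell^1$ bounds follow from (\ref{Kbound}) and (A3). Together they imply the $\ell^\infty$ bound.
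\end{proof}

We fix the scales
\begin{gather*}
m=\lfloor e^{(\log N)^{1/20}}\rfloor,\qquad M=\lfloor e^{(\log N)^{1/10}}\rfloor,\qquad R=M^{30},\qquad L=\lfloor N^{1/4}\rfloor,\\
T=(\log N)^4,\qquad T_0=(\log M)^4 .
\end{gather*}
In the list $\log N,m,M,N$, each term exceeds every fixed power of the preceding one. An event is {\it negligible} if its probability is $O(M^{-n})$ for every $n$. A configuration is {\it confined} if $\xi_x=0$ whenever $\dist(x/N,S)\ge N^{-1/(2A)}$. Let $G_0$ be the event that $X$ is confined and $\|h\|_\infty\le T$.

\begin{prop}\label{prop-height}
{\rm(i)} $\PP(G_0)\ge1-Ce^{-\beta(\log N)^2}$.

{\rm(ii)} Uniformly for integers $u$ with $\frac1{2m}\le\rho(u/N)\le1-\frac1{2m}$, we have outside a negligible event
\[
|h(x)-h(u)|\le C(\log M)^3\qquad\text{for all }|x-u|\le10R .
\]
\end{prop}

\begin{proof}
Let $\varphi_x=\sum_yg(x-y)\xi_y$ and $n_x=\log(3+|x-u|)$. Moving a particle from $x$ to a vacant site $y$ changes $H$ by
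\[
(\varphi_y+r_y)-(\varphi_x+r_x)+1+\log|x-y|,
\]
and $1+\log|x-y|\le n_x+n_y$. For fixed $x$ and $y$ the move is injective. So the probability that it is possible and lowers $H$ by more than $t+\frac2\beta(n_x+n_y)$ is at most $e^{-\beta t-2n_x-2n_y}$. Sum over $x$ and $y$, and put $\lambda=1+2/\beta$. With probability at least $1-Ce^{-\beta t}$, there is then a number $c_0=c_0(X)$ such that
\begin{equation}\label{hop}
\varphi_x+r_x\le c_0+\lambda n_x\quad\text{if }\xi_x>0,\qquad\varphi_x+r_x\ge c_0-t-\lambda n_x\quad\text{if }\xi_x<0 .
\end{equation}
The function $\zeta$ is $C^1$ near $S$. Hence (A1) and Lemma \ref{lem-H} give, for $|u|\le CN$,
\begin{equation}\label{sign}
\pm r_x-\lambda n_x\ge\tfrac12N|\zeta(x/N)|-C\log N\qquad\text{if }\pm\xi_x>0 .
\end{equation}
Consider the potential
\[
\Phi(z):=-\int\log|z-s|\,\xi_{\lfloor s\rfloor}\,ds .
\]
It is continuous on the Riemann sphere and vanishes at infinity. It is subharmonic off the intervals $[x,x+1]$ with $\xi_x>0$, and superharmonic off those with $\xi_x<0$. For $s\in[x,x+1]$, the difference $\Phi(s)-\varphi_x$ is the sum of $\xi_y$ against a kernel of size $O((1+|x-y|)^{-1})$ with increments $O((1+|x-y|)^{-2})$. This difference is therefore $O(\log N)$. If $\|h\|_\infty\le T$, summation by parts over $|x-y|>T$ shows that it is $O(\log T)$.

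(i) Take $u=0$ and $t=(\log N)^2$. By (\ref{hop}), (\ref{sign}) and the maximum principle,
\[
c_0-t-C\log N\le\Phi\le c_0+C\log N
\]
everywhere. As $\Phi(\infty)=0$, we get $|c_0|+\|\Phi\|_\infty\le Ct$. Returning to (\ref{hop}) and (\ref{sign}), we find $N|\zeta(x/N)|\le Ct$ whenever $\xi_x\ne0$. Thus $X$ is confined.

The function $\Psi(z)=\int\log(z-s)\xi_{\lfloor s\rfloor}ds$ is analytic in the upper half-plane, with $\operatorname{Re}\Psi=-\Phi$ and $\operatorname{Im}\Psi(x)=-\pi h(x)$. The gradient estimate for harmonic functions gives $|\Psi'(x+iy)|\le Ct/y$. Directly, $|\Psi'(x+iy)|\le C\log(N/y)$ for $y\le1$, and $\Psi(x+iN^2)=O(1)$. Integration in $y$ yields $|h(x)|\le C(\log N)^3\le T$.

(ii) Take $t=(\log M)^2$ and work on $G_0$. If $|x-u|\le N^\delta$, then $x/N\in S$, $|r_x-r_u|\le1$ and $\frac1{3m}\le\rho_x\le1-\frac1{3m}$. For other $x$ we have $n_x\ge\delta\log N$. So (\ref{sign}) shows that $\pm(r_x-r_u)\ge-Cn_x$ whenever $\pm\xi_x>0$. Put $c_1=c_0-r_u$ and
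\[
\Phi_0(z)=\frac{C_1}{2M}\int_{u-M}^{u+M}\log|z-s|\,ds=C_1\log(M+|z-u|)+O(C_1).
\]
If the constant $C_1$ is large, then (\ref{hop}) gives $\Phi-\Phi_0\le c_1$ on the intervals with $\xi_x>0$. Since $C_1/(2M)<1/(3m)$, the function $\Phi-\Phi_0$ is still subharmonic off these intervals, and it tends to $-\infty$ at infinity. Hence $\Phi\le c_1+\Phi_0$ everywhere. In the same way, $\Phi\ge c_1-t-\Phi_0$.

It follows that $\Phi$ oscillates by at most $2t$ on the disc $|z-u|\le100R$. For $y\le1$ we now have $|\Psi'(x+iy)|\le C\log(T/y)$. Integrating $\Psi'$ along the broken line through $u$, $u+10iR$, $x+10iR$ and $x$ proves the claim.
\end{proof}

\section{A lattice of auxiliary functions}

By (A2), $\rho$ is H\"older continuous on $[a_0,b_d]$ and piecewise strictly monotone on $S$. Moreover, for intervals $I'\subset I\subset S$,
\begin{equation}\label{doubling}
\osc_I\rho\ge\delta|I|^C,\qquad\int_{I'}|\rho'|\le C\Big(\frac{|I'|}{|I|}\Big)^\delta\osc_I\rho .
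\end{equation}

Consider the reduced fractions in $[0,1]$ with denominator at most $m$. Two consecutive ones, $p/q<p'/q'$, satisfy $p'q-pq'=1$ and $q+q'>m$. They bound a {\it Farey interval}, whose length $1/(qq')$ lies between $m^{-2}$ and $m^{-1}$.

A {\it knot} is an interior point $t$ of $S$ at which $\rho(t)$ is one of these fractions. We make one exception: $t$ is not counted if it can be joined to a local extremum of $\rho$ in the interior of $S$ by an interval on which $\osc\rho\le m^{-3}$. The knots cut the line into {\it cells}.

We attach a Farey interval to each cell, namely the one that $\rho$ enters when we enter the cell from a knot. A bounded cell is either mapped monotonically onto its Farey interval, or contains one interior extremum, or contains one gap. In the second case $\rho$ may leave the interval, but by at most $m^{-3}$. In every case $\rho$ varies by at least $m^{-3}$ on the cell. Consequently the knots are at distance at least $m^{-C}$ from each other and from $\partial S$. By (\ref{doubling}), the part of a cell lying in one band has length at most $m^{-\delta}$.

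On a cell with Farey interval $[p/q,p'/q']$, the barycentric coordinates of $\rho(s)$ belonging to $p/q$ and $p'/q'$ are, respectively,
\begin{equation}\label{bary}
q\,(p'-q'\rho(s))\qquad\text{and}\qquad q'(q\rho(s)-p).
\end{equation}
Take a fraction $p/q$ and a maximal run of consecutive cells whose Farey intervals have $p/q$ as an endpoint. Such a run has at most three cells. Let $\pi$ be the coordinate belonging to $p/q$ on the run, and zero elsewhere. We omit the runs which contain an unbounded cell, enumerate the other functions as $\pi_j$, with denominators $q_j$, and set
\[
\chi_j:=\pi_j/q_j .
\]
These functions are continuous, and at most two of them are nonzero at any point. We have $\sum\pi_j=1$ except on the first two and last two cells. At most $Cq$ indices have $q_j=q$. On each gap exactly one $\chi_j$ is nonzero; it equals $1$ there and has $q_j=1$. We call its index a {\it gap index}. Most importantly, (\ref{bary}) shows that on every cell
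\begin{equation}\label{integer}
\chi_j=P-Q\rho\qquad\text{with integers }|P|,|Q|\le m .
\end{equation}

From now on a function $\psi$ on $\R$ is identified with the sequence $x\mapsto\psi(x/N)$. Let $\cV$ be the real span and $\Lambda$ the integer span of the $\chi_j$. On $\cV$ we use the inner product $\ip{u,v}=\beta B(u,v)$, with norm $|u|$.

\begin{lem}\label{lem-chi}
{\rm(i)} $\|\na\chi_j\|_1\le C$ and $\|\na^2\chi_j\|_1\le N^{-\delta}$.

{\rm(ii)} If $j$ is not a gap index, then $|\chi_j|^2\le C/q_j$.

{\rm(iii)} If $\psi=\sum c_j\chi_j$, then $\max|c_j|\le m^C|\psi|$. In particular, $\Lambda$ is a lattice in $\cV$.
\end{lem}

\begin{proof}
Each $\pi_j$ is bounded by $2$ and has a bounded number of monotone pieces. This gives the first part of (i). The second follows from (\ref{integer}) and the regularity of the function $u_1'$ in the proof of Lemma \ref{lem-H}.

For (ii), put $q=q_j$. The support of $\pi_j$ is an interval $I\subset S$, or a union of two such intervals separated by a gap, which we treat separately. The two neighbors of the fraction $p/q$ have denominators in $(m-q,m]$. So the lengths of the two adjacent Farey intervals have ratio at most $m/(m-q+1)\le q$. By (\ref{doubling}), $|\pi_j(s)-\pi_j(s')|\le Cq(|s-s'|/|I|)^\delta$. Since $\pi_j$ has bounded variation, the corresponding sequence satisfies
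\[
\sum_x(\pi_j(x+k)-\pi_j(x))^2\le C\min\{qk\,(k/(N|I|))^\delta,\ N|I|\}.
\]
Multiplying by $J(k)$ and summing gives $B(\pi_j,\pi_j)\le Cq$, which is (ii).

For (iii), let $|c_j|=1$ be the largest coefficient. On a cell in the support of $\chi_j$, the density $\rho$ varies by at least $m^{-3}$, so (\ref{bary}) shows that $\sup_s|\psi(s)|\ge m^{-C}$. The function $\psi$ is H\"older continuous with constant $m^C$. Hence $|\psi(s)|\ge m^{-C}$ on an interval of length $m^{-C}$. The pairs with one point in this interval and the other in $[b_d,b_d+1]$ contribute at least $m^{-C}$ to $B(\psi,\psi)$.
\end{proof}

Call a continuous function $\psi$ {\it admissible} if it vanishes outside $[a_0,b_d]$, is constant on each gap, and $\psi'(s)\prod_i|(s-a_i)(s-b_i)|^{1/2}$ is H\"older continuous on $S$. Then $\psi'$ is regular. For two admissible functions,
\begin{equation}\label{Blimit}
B(\psi_1,\psi_2)\to-\iint\log|s-t|\,\psi_1'(s)\psi_2'(t)\,ds\,dt .
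\end{equation}
Indeed, $\int\psi_1'=0$, and $g(\lfloor Ns\rfloor-\lfloor Nt\rfloor)+\log N$ tends to $-\log|s-t|$ and is dominated by $C+|\log|s-t||$. Choose a point $\tau_j$ in the support of each $\pi_j$, taking the middle knot when the run consists of two cells, and put
\[
\psi^m:=\sum_j\psi(\tau_j)\pi_j\in\cV .
\]

\begin{lem}\label{lem-interp}
If $\psi$ is admissible, then $\int|(\psi-\psi^m)'|\le m^{-\delta}$. Hence $B(\psi-\psi^m,\psi-\psi^m)\to0$.
\end{lem}

\begin{proof}
Let $\varepsilon=m^{-\delta'}$, where $\delta'$ is much smaller than the exponents $\delta$ above. On a cell of $S$ at distance at least $\varepsilon$ from $E$, the function $\psi^m$ is affine in $\rho$ and agrees with $\psi$ at both ends. By Cauchy's mean value theorem, $(\psi^m)'/\rho'$ is a value taken by $\psi'/\rho'$ on the cell. The latter function has H\"older constant at most $\varepsilon^{-C}$ there. These cells therefore contribute at most $\varepsilon^{-C}m^{-\delta}\int_S|\rho'|$.

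The other cells form a bounded number of groups, and the variation of $\psi$ on each group and its neighboring cells is $O(\varepsilon^{1/2})$. On all but a bounded number of these cells, $\psi^m$ is monotone and agrees with $\psi$ at the ends. On each remaining bounded cell, $\psi^m=c_1\pi+c_2(1-\pi)$, where $\pi$ has bounded variation and $c_1-c_2=O(\varepsilon^{1/2})$; an omitted function is counted here with coefficient $0$. This proves the first claim, and the second follows from (\ref{Bbound}).
\end{proof}

We now relate linear statistics to $\cV$. Let $f$ be a bounded $C^2$ function on $\R$. There is a unique admissible $\psi_f$ for which the potential
\[
\tilde f(s):=-\int\log|s-t|\,\psi_f'(t)\,dt
\]
differs from $f$ by a constant on $S$. This follows from the classical inversion formula for the Cauchy integral on a union of intervals \cite[Chapter 11]{Mus}. That formula contains $d+1$ free constants. They are fixed by the condition $\int\psi_f'=0$ and the equality of $\tilde f-f$ on the different bands, and this linear system is nonsingular because the logarithmic energy is positive. Put
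\begin{equation}\label{Q}
\cQ(f,f^*):=\int f^*\psi_f'\,ds=-\iint\log|s-t|\,\psi_f'(s)\psi_{f^*}'(t)\,ds\,dt,\qquad e_f:=\psi_f^m/\beta .
\end{equation}
For $1\le i\le d$, let $f_i$ be a smooth function equal to $1$ near $(-\infty,b_{i-1}]$ and to $0$ near $[a_i,\infty)$. The matrix
\begin{equation}\label{period}
\mathbf Q:=(\cQ(f_i,f_j))_{i,j=1}^d
\end{equation}
is positive definite. Let $\Lambda^*$ be the lattice dual to $\Lambda$. We define $\kappa_i\in\Lambda^*$ by requiring that $\ip{\kappa_i,\psi}$ be the value of $\psi$ on the $i$-th gap.

\begin{lem}\label{lem-stat}
We have $\ip{e_f,e_{f^*}}\to\cQ(f,f^*)/\beta$ and $|\kappa_i-e_{f_i}|\to0$. Uniformly on $G_0$,
\[
\cN(f)=\sum_x\rho_xf(x/N)+\beta B(h,e_f)+o(1).
\]
\end{lem}

\begin{proof}
The first claim follows from (\ref{Blimit}) and Lemma \ref{lem-interp}. By (\ref{K}), $\sum_yg(x-y)\na\psi_f(y)=\tilde f(x/N)+N^{-1}\cK\psi_f'(x)$. So (\ref{Kbound}) gives, for $u$ supported in $[-CN,CN]$,
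\begin{equation}\label{dual}
B(u,\psi_f)=\sum_x\na u(x)\tilde f(x/N)+O(N^{-\delta}\|u\|_\infty).
\end{equation}

Take $u=h$. On each component of the complement of $NS$, the charges have one sign, apart from at most one site. So on $G_0$ the total absolute charge off $NS$ is $O(T)$. By confinement and the H\"older continuity of $\tilde f$, we may replace $\tilde f$ by $f$ in (\ref{dual}). By (\ref{Bbound}) and Lemma \ref{lem-interp}, replacing $\psi_f$ by $\psi_f^m$ costs $O(Tm^{-\delta}\log N)$. This proves the last claim.

Next take $u=\chi_j$ and $f=f_i$. We obtain $B(\chi_j,\psi_{f_i})=\ip{\kappa_i,\chi_j}+O(N^{-\delta})$. By Lemma \ref{lem-chi}(iii), $B(\psi,\psi_{f_i})=\ip{\kappa_i,\psi}+o(|\psi|)$ uniformly on $\cV$. By Lemma \ref{lem-interp} and the Cauchy--Schwarz inequality, $B(\psi,\psi_{f_i})=\ip{e_{f_i},\psi}+o(|\psi|)$ as well.
\end{proof}

Let $\Lambda_0\subset\Lambda^*$ be the integer span of $\kappa_1,\dots,\kappa_d$; it is $\{0\}$ when there is one band. The next lemma says that the only discreteness of $\Lambda$ which survives in the limit is that of the values on the gaps.

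\begin{lem}\label{lem-dual}
$\sum_{k\in\Lambda^*\setminus\Lambda_0}e^{-2|k|^2}\to0$ as $N\to\infty$.
\end{lem}

\begin{proof}
A vector $k\in\Lambda^*$ is determined by the integers $k_j=\ip{k,\chi_j}$. Let $\sum'$ denote a sum without the gap indices, and let $\psi=\sum'q_jk_j\chi_j$. At most four of the $\chi_j$ contribute to any difference $\psi(x)-\psi(y)$. Hence, by Lemma \ref{lem-chi}(ii),
\[
|\psi|^2\le4{\sum}'q_j^2k_j^2|\chi_j|^2\le C{\sum}'q_jk_j^2=C\ip{k,\psi}.
\]
It follows that
\begin{equation}\label{kj}
{\sum}'q_jk_j^2\le C|k|^2 .
\end{equation}
For an admissible function $u$ we also have
\begin{equation}\label{test}
\Big|\sum_ju(\tau_j)q_jk_j\Big|=|\ip{k,u^m}|\le|k|\,|u^m| .
\end{equation}
Choose $u$ smooth, equal to $1$ near one gap and to $0$ near the others. Together with (\ref{kj}), this bounds $|k_j|$ for the gap indices and gives $\sum_jq_j|k_j|\le C(1+|k|^2)$. As at most $Cq$ indices have $q_j=q$,
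\[
\sum_{k\in\Lambda^*}e^{-|k|^2}\le C\prod_j\sum_{n\in\Z}e^{-\delta q_j|n|}\le C .
\]

It remains to show that, for fixed $K$ and large $N$, every $k\in\Lambda^*$ with $|k|\le K$ lies in $\Lambda_0$. By (\ref{kj}), $k_j=0$ if $q_j>q_0:=\max(1,CK^2)$. Apart from the gap indices, the functions $\chi_j$ with $q_j\le q_0$ have supports which shrink to distinct points. These are the finitely many interior points of $S$ at which $\rho$ is a fraction with denominator at most $q_0$.

Fix one such point, with index $j$. A point has zero $H^{1/2}$ capacity. So there is a smooth $u$, equal to $1$ near this point and supported in as small a neighborhood as we please, whose energy (\ref{Blimit}) is less than $1/(4\beta K^2)$. For large $N$, (\ref{test}) then reads $q_j|k_j|<1$. Hence $k_j=0$.
\end{proof}

Put $\gamma_0(v)=e^{-|v|^2/2}$ and $\Theta(v)=\sum_{\psi\in\Lambda}\gamma_0(v+\psi)$. Let $\mu_v$ be the probability measure on $v+\Lambda$ with masses $\gamma_0(v+\psi)/\Theta(v)$. By Poisson summation and Lemma \ref{lem-dual},
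\begin{equation}\label{poisson}
\Theta(v)\int e^{i\ip{u,y}}d\mu_v(y)=c_\Lambda\Big[\sum_{k\in\Lambda_0}e^{-|u-2\pi k|^2/2+2\pi i\ip{k,v}}+o(1)\Big]
\end{equation}
uniformly for all $v$ and bounded $u$, where $c_\Lambda>0$ depends only on $\Lambda$. By Lemma \ref{lem-stat}, the Gram matrix of the $\kappa_i$ tends to $\mathbf Q/\beta$. For $u=0$, Poisson summation in $\R^d$ therefore shows that the bracket lies between two positive constants. Consequently, for all $u,v\in\cV$,
\begin{equation}\label{subgauss}
\int e^{\ip{u,y}}d\mu_v(y)=e^{|u|^2/2}\,\frac{\Theta(v-u)}{\Theta(v)}\le Ce^{|u|^2/2}.
\end{equation}
The gradient of $\log\Theta$ is minus the mean of $\mu_v$, so it is bounded. Since $\dim\cV\le Cm^2$, we also get
\begin{equation}\label{tail}
\mu_v\{|y|>M/2\}\le e^{-M}.
\end{equation}

\section{Construction of the surgeries}

Fix a knot $t$, with $\rho(t)=p/q$. By (A2),
\begin{equation}\label{slope}
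\rho_x=p/q+O(N^{-3/4+o(1)})\qquad\text{for }|x-Nt|\le5ML .
\end{equation}
For a word $\om=\om_1\cdots\om_n$ in the letters $0$ and $1$, we define its heights and its energy by
\[
\om[i]:=\om_1+\dots+\om_i-ip/q,\qquad\cE(\om):=\frac12\sum_{0\le i<j\le n}J(j-i)(\om[j]-\om[i])^2 .
\]
The word is {\it flat} if its heights oscillate by at most $T_0$. A {\it segment} is a flat word of length $q$ with exactly $p$ ones. For a segment $\om^0$ and flat words $\om^\pm$ of length $R$, the {\it cost} of an insertion is
\[
\mathfrak c(\om^-,\om^0,\om^+):=\cE(\om^-\om^0\om^+)-\cE(\om^-\om^+).
\]
Only pairs which straddle a junction contribute to $\mathfrak c-\cE(\om^0)$. Hence
\begin{equation}\label{glue}
|\mathfrak c(\om^-,\om^0,\om^+)-\cE(\om^0)|\le CT_0^2\log R=o(\log N).
\end{equation}
Let $\Gamma_t$ be the sum of $e^{-\beta\cE(\om^0)}$ over all segments. Then $|\log\Gamma_t|\le m^C$.

We regard $X$ as the word $(\eta_x)$. If its subwords $\om^-$ on $[x-R,x)$ and $\om^+$ on $[x,x+R)$ are flat, put
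\[
\ins(x):=\Gamma_t^{-1}\sum_{\om^0}e^{-\beta\mathfrak c(\om^-,\om^0,\om^+)},
\]
and otherwise put $\ins(x)=0$. By (\ref{glue}), the nonzero values lie between $N^{-o(1)}$ and $N^{o(1)}$. Put $\del(x)=1$ if the subword on $[x-R,x+q+R)$ has the form $\om^-\om^0\om^+$ described above, and $\del(x)=0$ otherwise.

The {\it zones} of the knot $t$ are the intervals of integers
\[
Z_{t,n}:=\lfloor Nt\rfloor+[3nL,(3n+1)L),\qquad0\le n\le M .
\]
For a zone $Z$, we write $t_Z,p_Z,q_Z$ for the data of its knot, and
\[
I_Z:=\sum_{x\in Z}\ins(x),\qquad D_Z:=\sum_{x\in Z}\del(x),\qquad\theta_Z:=\log(\Gamma_{t_Z}I_Z/D_Z).
\]
The zone is {\it good} if $I_Z,D_Z\ge N^{1/5}$; we use $\theta_Z$ only in that case. Let $G_1$ be the part of $G_0$ on which all zones are good.

\begin{lem}\label{lem-good}
The complement of $G_1$ is negligible.
\end{lem}

\begin{proof}
There are at most $M^2$ zones, so it is enough to consider one. Cut it into blocks of length $10R$. By Proposition \ref{prop-height}(ii), (\ref{slope}) and Markov's inequality, at least half of the blocks carry flat words, outside a negligible event. In the middle third of a flat block we have $\ins(x)>0$.

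The sum $\eta_x+\dots+\eta_{x+q-1}$ changes by at most $1$ when $x$ increases by $1$. If it never equaled $p$ in the middle third, it would stay on one side of $p$, and the heights would change by at least $R/m>T_0$. So each flat block contains a site with $\del(x)=1$. Thus $I_Z,D_Z\ge N^{1/4-o(1)}$.
\end{proof}

A {\it plan} is a family $k=(k_Z)$ of integers, indexed by the zones of all knots, such that
\[
\sum_Z|k_Z|\le M^{10},\qquad\sum_Zk_Zp_Z=\sum_Zk_Zq_Z=0 .
\]
With it we associate the continuous, compactly supported function
\[
\psi_k(s):=\sum_Zk_Z\,(p_Z-q_Z\rho(s))\,\mathbf 1_{s>t_Z}.
\]
A {\it surgery} on $X$ with plan $k$ consists of an ordered list of $|k_Z|$ sites in each zone $Z$, called {\it cuts}, at mutual distances at least $4R$. If $k_Z>0$, each cut $x$ must have $\ins(x)>0$, and we choose a segment and insert it just before the letter $\eta_x$. If $k_Z<0$, each cut must have $\del(x)=1$, and we delete the segment starting at $x$.

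The letters to the left of all cuts keep their places. By the conditions on $k$, so do the letters to the right of all cuts, and the result $X'$ again has $N$ particles. No letter moves by more than $M^{11}$. Every cut has a cost $\mathfrak c$, computed from its segment and the two adjacent words. We write $h'$ for the height function of $X'$. Finally, $X$ is {\it tame} if it is confined and $\|h\|_\infty\le3T$.

\begin{lem}\label{lem-energy}
Let $X$ be tame, let $X'$ arise from a surgery with plan $k$, and put $\psi=\psi_k$. Then
\begin{equation}\label{DH}
H(X')-H(X)=\sum_{\rm insertions}\mathfrak c-\sum_{\rm deletions}\mathfrak c+\Delta_k(X)+O(M^{-10}),
\end{equation}
where
\[
\Delta_k(X):=B(h,\psi)+\tfrac12B(\psi,\psi)+\sum_xr^0_x\na\psi(x).
\]
Moreover, $B(h'-h-\psi,\chi_j)=O(N^{-\delta})$ for all $j$.
\end{lem}

\begin{proof}
We perform the surgery on the sequence $h$ as well. At an insertion we put the entries $h(x)+\om^0[i]$, $0\le i<q$, just before $h(x)$. At a deletion we remove $h(x),\dots,h(x+q-1)$. Call the result $\tilde h$, and write
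\[
h'=\tilde h+\psi+u .
\]
The sequences $\tilde h-h$, $\psi$ and $u$ are supported inside $(Na_0,Nb_d)$, and $\|\tilde h\|_\infty\le M$. As in Lemma \ref{lem-chi}(i), $\|\na\psi\|_1\le N^{o(1)}$ and $\|\na^2\psi\|_1\le N^{-\delta}$. We divide the rest of the proof into four steps.

{\it Step 1. The remainder $u$.} There are $N^{1/4+o(1)}$ sites within distance $4ML$ of the points $Nt$, $t$ a knot. At such a site, $\na h'-\na\tilde h$ and $\na\psi$ are $O(N^{-3/4+o(1)})$. This follows from (\ref{slope}) and the fact that $\om^0[q]=0$ for a segment.

Between two consecutive knots, $\psi=P-Q\rho$, and away from the above sites every letter has moved by exactly $Q$. There,
\[
\na u(x)=\rho_{x-Q}-\rho_x+Q\big[\rho(\tfrac{x+1}N)-\rho(\tfrac xN)\big].
\]
The sum of the absolute values over this stretch is at most $|Q|\sup\int|\rho'(s+s')-\rho'(s)|\,ds$. Here the integral is over a neighborhood of $[a_0,b_d]$ and the supremum is over $|s'|\le(|Q|+1)/N$. By regularity, we conclude that $\|u\|_\infty\le\|\na u\|_1\le N^{-\delta}$.

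{\it Step 2. The energy of $\tilde h$.} Pass from $h$ to $\tilde h$ one cut at a time, and consider an insertion. Its window consists of the new entries and the old entries within distance $R$ of the cut. By (\ref{slope}), the pairs inside the window change $\frac12B$ by $\mathfrak c+O(N^{-1/2})$. Pairs of old entries on the same side of the cut are unaffected.

A pair of old entries on opposite sides, not both in the window, has distance $n\ge R$. Its coefficient changes by $O(qn^{-3})$, and there are at most $n$ such pairs for each $n$. The pairs formed by a new entry and an entry outside the window have total coefficient $O(q/R)$. The error for one cut is thus $O(M^2m/R)$. A deletion is treated in the same way, and so
\[
\tfrac12B(\tilde h,\tilde h)-\tfrac12B(h,h)=\sum_{\rm insertions}\mathfrak c-\sum_{\rm deletions}\mathfrak c+O(M^{-10}).
\]

{\it Step 3. Slowly varying terms.} At most $M^{11}$ entries are inserted or deleted, and the others move by at most $M^{11}$. Hence, for any sequence $y$,
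\[
\Big|\sum_x(\tilde h(x)-h(x))y(x)\Big|\le CM^{12}(\|y\|_\infty+\|\na y\|_1),
\]
with the norms taken on $[Na_0,Nb_d]$. For $y=\na r^0$, the right side is $O(N^{-\delta})$ by Lemma \ref{lem-H}. The same holds for $y=\cJ\psi$ and $y=\cJ\chi_j$, by (\ref{Bbound}), because these sequences vanish at infinity and $\na\cJ=\cJ\na$. The terms containing $u$ are $O(N^{-\delta})$ by Step 1, (\ref{Bbound}) and Lemma \ref{lem-H}. We obtain the last assertion of the lemma, together with
\begin{align*}
\tfrac12B(h',h')&=\tfrac12B(\tilde h,\tilde h)+B(h,\psi)+\tfrac12B(\psi,\psi)+O(N^{-\delta}),\\
\sum r^0\,\na(h'-h)&=\sum r^0\,\na\psi+O(N^{-\delta}).
\end{align*}

{\it Step 4. The term $\sum N\zeta(x/N)\xi_x$.} This term can change only on the gaps. Near a gap the word is translated by at most $M^{11}$. Suppose that $\rho=0$ on the gap. As $X$ is tame, at most $CM^{11}$ particles lie in the gap before or after the translation, and all are within $N^{1-\delta}$ of its ends. The function $\zeta'$ is H\"older continuous there and vanishes on $S$. So the change is $O(N^{-\delta})$. If $\rho=1$ on the gap, the same argument applies to the vacant sites.

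Adding the results of Steps 2--4 gives (\ref{DH}).
\end{proof}

\begin{lem}\label{lem-count}
Let $k$ be a plan, and let $G(k)$ be the event that $X$ is tame and all zones with $k_Z\ne0$ are good. For every function $F\ge0$ on configurations,
\[
\E\Big[\mathbf 1_{G(k)}\exp\Big(\sum_Zk_Z\theta_Z-\beta\Delta_k\Big)\min_{X'}F(X')\Big]\le(1+CM^{-10})\,\E F,
\]
where the minimum is over the results of all surgeries on $X$ with plan $k$.
\end{lem}

\begin{proof}
Give a surgery the weight $\varpi=\prod_{\rm insertions}e^{-\beta\mathfrak c}$, and put
\[
W_k(X):=\prod_{k_Z>0}(\Gamma_{t_Z}I_Z)^{k_Z}\prod_{k_Z<0}D_Z^{-k_Z},\qquad\text{so that}\qquad\frac{W_k}{W_{-k}}=\exp\Big(\sum_Zk_Z\theta_Z\Big).
\]
Let $X\in G(k)$. Without the condition on the distances between cuts, the total weight of the surgeries on $X$ would be $W_k(X)$. When the cuts are chosen in turn, this condition removes at most $N^{o(1)}$ from a factor $I_Z$ or $D_Z$. So the total weight is $(1+O(N^{-\delta}))W_k(X)$.

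Each surgery $X\to X'$ has a reverse $X'\to X$, with plan $-k$ and weight $\varpi^*=\prod_{\rm deletions}e^{-\beta\mathfrak c}$. The configuration $X'$ and the reverse determine $X$ and the original surgery. The cuts of the reverse lie in the zones enlarged by $M^{11}$ on each side. Let $W^+_{-k}$ be defined with these enlarged zones. Then the reverse surgeries starting from a given $X'$ have total weight at most $W^+_{-k}(X')$.

Except within distance $2R$ of the cuts, the values of $\ins$ and $\del$ are carried along with the letters. Therefore $W^+_{-k}(X')=(1+O(N^{-\delta}))W_{-k}(X)$. By (\ref{DH}),
\[
\PP(X)\,e^{-\beta\Delta_k(X)}\frac{\varpi}{W_{-k}(X)}\le(1+CM^{-10})\,\PP(X')\frac{\varpi^*}{W^+_{-k}(X')} .
\]
Multiply by $F(X')$, and sum over $X\in G(k)$ and all surgeries on $X$.
\end{proof}

The numbers $\theta_Z$ depend on the microscopic structure of the gas, which we do not know. We now show that they do not fluctuate.

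\begin{lem}\label{lem-theta}
For each knot $t$ there is a nonrandom number $\theta_t$, with $|\theta_t|\le m^C$, such that $|\theta_{Z_{t,0}}-\theta_t|\le2M^{-6}$ outside a negligible event, uniformly in $t$.
\end{lem}

\begin{proof}
Write $Z_n=Z_{t,n}$ and $\theta^{(n)}=\theta_{Z_n}$. For $1\le n\le M$, let $\mathcal B_n$ be the event that $X$ is tame, $Z_0$ and $Z_n$ are good, and $|\theta^{(0)}-\theta^{(n)}|>M^{-6}$. The two plans with $k_{Z_0}=-k_{Z_n}=\pm M^9$ and no other entries have $\psi_k=0$. So Lemma \ref{lem-count} with $F=1$ gives
\begin{equation}\label{Bn}
\PP(\mathcal B_n)\le4e^{-M^3}.
\end{equation}

Let $X$ and $Y$ be independent samples, and suppose that both lie in $G_1$. The difference of their height functions is an integer of size at most $2T$. Among the $M$ sites $u_n=\lfloor Nt\rfloor+(3n-1)L$, $1\le n\le M$, there are thus two, $u_n<u_{n'}$, at which it has the same value. Exchange the subwords of $X$ and $Y$ on $[u_n,u_{n'})$.

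This produces two tame configurations $X^*$ and $Y^*$ with $N$ particles each. In $H(X)+H(Y)$, the linear terms are unchanged, and so is the contribution of the pairs lying both inside or both outside $[u_n,u_{n'}]$. The sum therefore changes by at most $CT^2\log N$. For fixed $n$ and $n'$, the exchange is injective.

Now $X^*$ agrees with $X$ near $Z_0$ and with $Y$ near $Z_n$. If $|\theta^{(0)}(X)-\theta^{(0)}(Y)|>2M^{-6}$, then either $Y\in\mathcal B_n$ or $X^*\in\mathcal B_n$. By (\ref{Bn}), the probability that $X,Y\in G_1$ and this inequality holds is at most
\[
CM^2e^{CT^2\log N}e^{-M^3}\le e^{-M}.
\]
By Fubini's theorem and Lemma \ref{lem-good}, we can take $\theta_t=\theta^{(0)}(Y)$ for a suitable fixed $Y\in G_1$.
\end{proof}

Let $\psi\in\cV$. On each cell, $\psi=P-Q\rho$ with unique $P$ and $Q$. Since $\psi$ is continuous, the jump of $(P,Q)$ at a knot $t$ with $\rho(t)=p/q$ has the form $k_t(\psi)\,(p,q)$, where $k_t(\psi)$ is linear in $\psi$. If $\psi\in\Lambda$, then $k_t(\psi)$ is an integer, by (\ref{integer}) and because $p$ and $q$ are coprime. If also $|\psi|\le M$, then $\sum_t|k_t(\psi)|\le M^2$ by Lemma \ref{lem-chi}(iii). Placing $k_t(\psi)$ on the zone $Z_{t,0}$ then gives a plan $k$ with $\psi_k=\psi$.

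Define a nonrandom linear functional $\ell$ on $\cV$, and a random vector $v=v(X)\in\cV$, by
\begin{equation}\label{v}
\ell(\psi):=\sum_tk_t(\psi)\theta_t-\beta\sum_xr^0_x\na\psi(x),\qquad\ip{v,\psi}:=\beta B(h,\psi)-\ell(\psi).
\end{equation}
The next result states that the law of $v$ is almost unchanged when $v$ is resampled from the discrete Gaussian measure on its own coset of $\Lambda$.

\begin{prop}\label{prop-resample}
Uniformly for functions $F_0:\cV\to[-1,1]$ with Lipschitz constant at most $M$,
\[
\E F_0(v)=\E\int F_0\,d\mu_v+O(M^{-4}).
\]
\end{prop}

\begin{proof}
Let $G_2$ be the part of $G_1$ on which the estimate of Lemma \ref{lem-theta} holds at every knot. Its complement is negligible. On $G_2$ we have $|\ip{v,\chi_j}|\le m^C$ for all $j$, and hence $|v|\le m^C$ by Lemma \ref{lem-chi}(iii).

Fix $\psi\in\Lambda$ with $|\psi|\le M$, and let $k$ be its plan. On $G_2$, (\ref{v}) gives
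\[
\exp\Big(\sum_Zk_Z\theta_Z-\beta\Delta_k\Big)=e^{-\ip{v,\psi}-|\psi|^2/2+O(M^{-4})}=\frac{\gamma_0(v+\psi)}{\gamma_0(v)}(1+O(M^{-4})).
\]
By the last part of Lemma \ref{lem-energy} and Lemma \ref{lem-chi}(iii), every surgery with this plan gives $v(X')=v(X)+\psi+O(N^{-\delta})$. Let $F_1=2\pm F_0$, and apply Lemma \ref{lem-count} to
\[
F=F_1(v)\,\gamma_0(v-\psi)/\Theta(v).
\]
On the ball $|v|\le2M$, the function $\log F$ has Lipschitz constant $O(M)$. Since $\Theta$ is $\Lambda$-periodic, we obtain
\[
\E\Big[\mathbf 1_{G_2}\frac{\gamma_0(v+\psi)}{\Theta(v)}F_1(v+\psi)\Big]\le(1+CM^{-4})\,\E\Big[F_1(v)\frac{\gamma_0(v-\psi)}{\Theta(v)}\Big].
\]
Now sum over $|\psi|\le M$. On the right, the weights add up to at most $1$. On the left, the omitted vectors $\psi$ are controlled by (\ref{tail}). Thus $\E\int F_1\,d\mu_v\le\E F_1(v)+CM^{-4}$. The two choices of sign in $F_1$ give the result.
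\end{proof}

\section{Main results}

Let $\nu_i$ be the number of particles $x$ for which $x/N$ lies to the left of the midpoint of the $i$-th gap, and let $\nu=(\nu_1,\dots,\nu_d)$. Recall $\cQ$ and $\mathbf Q$ from (\ref{Q}) and (\ref{period}); they depend only on the set $S$. Every test function is the sum of a linear combination of $f_1,\dots,f_d$ and a function $\cQ$-orthogonal to all of them. For confined configurations, $\cN(f_i)-\nu_i$ is a constant. The following theorem therefore describes all smooth linear statistics.

\begin{thm}\label{main}
Let $\beta>0$, and assume {\rm(A1)--(A3)}. Let $f$ be a bounded real $C^2$ function with $\cQ(f,f_i)=0$ for $1\le i\le d$. As $N\to\infty$, the variable $\cN(f)-\E\cN(f)$ converges in distribution, and with all its moments, to a centered Gaussian variable of variance $\cQ(f,f)/\beta$.

If there is one band $[a,b]$, the orthogonality condition is empty and the variance is given by {\rm(\ref{var})}.

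If $d\ge1$, there are vectors $s_N\in\R^d$, independent of $f$, such that for each $t\in\R$ and uniformly in $n\in\Z^d$,
\begin{equation}\label{joint}
\E\big[e^{it(\cN(f)-\E\cN(f))}\mathbf 1_{\nu=n}\big]=e^{-t^2\cQ(f,f)/(2\beta)}\,p_N(n)+o(1),
\end{equation}
where $p_N$ is the probability distribution on $\Z^d$ proportional to
\[
\exp\Big(-\frac\beta2\,(n-s_N)\cdot\mathbf Q^{-1}(n-s_N)\Big).
\]
\end{thm}

\begin{proof}
Put $A_N=\sum\rho_xf(x/N)+\ell(e_f)$. By Lemma \ref{lem-stat} and (\ref{v}), we have on $G_0$
\begin{equation}\label{link}
\ip{v,e_f}=\cN(f)-A_N+o(1),\qquad\ip{v,e_{f_i}}=\nu_i-s_{N,i}+o(1),
\end{equation}
with nonrandom numbers $s_{N,i}$. Apply Proposition \ref{prop-resample} to $F_0(y)=\min(1,|\ip{y,\kappa_i-e_{f_i}}|)$. By (\ref{subgauss}) and Lemma \ref{lem-stat}, $\ip{v,\kappa_i-e_{f_i}}\to0$ in probability. Hence
\begin{equation}\label{phase}
\ip{v,\kappa_i}-(\nu_i-s_{N,i})\to0\qquad\text{in probability}.
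\end{equation}

Let $u=te_f+\sum t_i\kappa_i$ with $\mathbf t=(t_1,\dots,t_d)\in\R^d$. Apply Proposition \ref{prop-resample} to the real and imaginary parts of $e^{i\ip{u,y}}$, and evaluate the integral by (\ref{poisson}). For $k=\sum n_i\kappa_i$, Lemma \ref{lem-stat} and the orthogonality condition give
\[
\beta|u-2\pi k|^2=t^2\cQ(f,f)+(\mathbf t-2\pi n)\cdot\mathbf Q(\mathbf t-2\pi n)+o(1+|n|^2).
\]
As the $\nu_i$ are integers, (\ref{phase}) allows us to replace $e^{2\pi i\ip{k,v}}$ by the nonrandom number $e^{-2\pi i\,n\cdot s_N}$. Therefore
\begin{align*}
\E\,e^{it(\cN(f)-A_N)+i\mathbf t\cdot(\nu-s_N)}
&=e^{-t^2\cQ(f,f)/(2\beta)}\,
\frac{\sum_ne^{-(\mathbf t-2\pi n)\cdot\mathbf Q(\mathbf t-2\pi n)/(2\beta)-2\pi i\,n\cdot s_N}}
{\sum_ne^{-2\pi^2n\cdot\mathbf Qn/\beta-2\pi i\,n\cdot s_N}}+o(1)\\
&=e^{-t^2\cQ(f,f)/(2\beta)}\sum_np_N(n)e^{i\mathbf t\cdot(n-s_N)}+o(1),
\end{align*}
where the second line is Poisson summation in $\R^d$. Taking $\mathbf t=0$ gives the Gaussian limit, and Fourier inversion over $\mathbf t\in[-\pi,\pi]^d$ gives (\ref{joint}), both with $A_N$ in place of $\E\cN(f)$.

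We turn to the moments. On $G_0$, summation by parts gives $\cN(f)-\sum\rho_xf(x/N)=O(T)$. Since $\cN(f)-A_N$ is tight, $\ell(e_f)=O(T)$. So $|\ip{v,e_f}|\le T^2$ on $G_0$. For each fixed $j$, Proposition \ref{prop-resample} and (\ref{subgauss}) give
\[
\E\min(T^2,|\ip{v,e_f}|)^j\le C_j+CT^{2j}M^{-4}.
\]
Outside $G_0$ we use the bound $|\cN(f)-A_N|\le CN$ and Proposition \ref{prop-height}(i). By (\ref{link}), every moment of $\cN(f)-A_N$ is bounded in $N$, and hence all moments converge. In particular, $\E\cN(f)-A_N\to0$.

Finally, let $d=0$ and $s=\frac{a+b}2+\frac{b-a}2\cos\vartheta$. The expansion of the logarithmic kernel in Chebyshev polynomials gives $\psi_f(s)=-\frac1\pi\sum_{k\ge1}\hat f_k\sin k\vartheta$. Thus $\cQ(f,f)=\frac12\sum k\hat f_k^{\,2}$, which is (\ref{var}).
\end{proof}

\begin{cor}
For the Meixner weight {\rm(\ref{meixner})} and every $\beta>0$, the linear statistics are asymptotically Gaussian with variance {\rm(\ref{var})}, where $a$ and $b$ are given in {\rm(\ref{ab})}. After a nonrandom centering, the variables $\sum_i\log(1-x_i/(Nz))$, $z\in\mathbb C\setminus[0,b]$, converge in finite-dimensional distributions to a centered Gaussian field $\mathcal G$ with $\mathcal G(\bar z)=\overline{\mathcal G(z)}$ and
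\[
\E\,\mathcal G(z)\mathcal G(z')=-\frac2\beta\log\big(1-y(z)y(z')\big),\qquad
y(z):=\frac{\sqrt{z-a}-\sqrt{z-b}}{\sqrt{z-a}+\sqrt{z-b}} .
\]
\end{cor}

\begin{proof}
The hypotheses were checked in Section 2. By confinement, we may modify $\log(1-s/z)$ away from $[0,b]$ to make it smooth and bounded. Its Chebyshev coefficients on $[a,b]$ are $-2y(z)^k/k$. Apply Theorem \ref{main} to real linear combinations of the real and imaginary parts of these functions.
\end{proof}

The proof of Theorem \ref{main} depends on the variation of $\rho$. We now show that no theorem of this kind can cover all the classical weights. Take the symmetric Krawtchouk weight
\begin{equation}\label{kraw}
w(x)=\binom{2N-1}x,\qquad0\le x\le2N-1 .
\end{equation}
Its single band is the whole interval $\cI=[0,2]$, on which $\rho=1/2$. For $f(s)=s$, formula (\ref{var}) gives the variance $1/(2\beta)$, and at $\beta=2$ the Gaussian limit with this variance does hold \cite{BD}.

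\begin{thm}\label{fail}
There is a constant $\beta_0$ with the following property. For the weight {\rm(\ref{kraw})}, $f(s)=s$ and $\beta\ge\beta_0$, we have
\[
\PP\big(|\cN(f)-\E\cN(f)|\ge3/8\big)\ge1/4
\]
for infinitely many $N$. In particular, $\cN(f)-\E\cN(f)$ does not converge to a Gaussian variable with the variance {\rm(\ref{var})}.
\end{thm}

\begin{proof}
Here $\rho_x=1/2$ on $\Omega$, and $-\frac12\log w(x)+\sum_yg(x-y)\rho_y$ is exactly constant. So $\PP(X)$ is proportional to $e^{-\beta B(h,h)/2}$, where $h$ is a path with steps $\pm1/2$ on $[0,2N]$ which vanishes outside $(0,2N)$. By summation by parts and the symmetry $h\to-h$,
\[
\cN(f)-\E\cN(f)=-N^{-1}\sum_xh(x).
\]

Condition on $|h|$. The signs of the nonzero values of $h$ form a ferromagnetic Ising model without external field. Its couplings are $K_{xy}=\beta J(x-y)|h(x)||h(y)|$, except that neighboring sites have infinite coupling. In the random-cluster representation, the clusters receive independent symmetric signs, and the open edges dominate independent percolation with probabilities $\tanh K_{xy}\ge1-e^{-K_{xy}}$; see \cite[\S1.4 and \S3.4]{Gr}. At the $N$ odd sites we have $|h|\ge1/2$. So two odd sites at distance $2n$ have $K_{xy}\ge\beta/(16n^2)$.

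We use the following fact, established by Duminil-Copin, Garban and Tassion in the proof of \cite[Theorem 1(i)]{DGT}. Let each pair $\{i,j\}\subset\{1,\dots,N\}$ be open independently with probability at least $1-e^{-\lambda/(i-j)^2}$, where $\lambda$ is a sufficiently large constant. Then, for infinitely many $N$, there is with probability at least $1/2$ a cluster of at least $3N/4$ sites.

For $\beta\ge16\lambda$ and these $N$, with probability at least $1/2$ some cluster contributes at least $3/8$ in absolute value to $N^{-1}\sum h(x)$. Given the clusters, the contribution of the others is symmetric and independent of it. This proves the inequality. By Chebyshev's inequality, a centered Gaussian variable with variance $1/(2\beta)$ does not satisfy it when $\beta\ge15$.
\end{proof}

\begin{rem}
At $\beta=2$, Theorem \ref{main} agrees with the results of \cite{BD,BGG,BGG2}. For general $\beta$, the Gaussian variance and the quadratic form of the discrete Gaussian are those of the continuous gas in \cite{Jo98,Sh,BG}. We have not computed the centering. Proposition \ref{prop-height} gives $\E\cN(f)=N\int f\rho+O((\log N)^4)$, while the finer terms of $\E\cN(f)$ and $s_N$ are expressed in {\rm(\ref{v})} through the numbers $\theta_t$, for which we have no closed formula.
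\end{rem}

\end{document}
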